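# The supercritical arboreal gas has infinitely many infinite trees above four dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the arboreal gas on $\mathbb Z^d$ has exactly one translation-invariant Gibbs measure, for every $d$ and every $\beta$. If $d\ge5$ and this measure percolates, it has infinitely many infinite trees and its two-point function is of order $|x|^{4-d}$. The statement on the number of trees was conjectured by Bauerschmidt–Crawford–Helmuth and Halberstam–Hutchcroft. We also show that the finite-tree two-point function is of order $|x|^{2-d}$ throughout the percolating phase, and that the model percolates for large $\beta$ on every transient transitive graph.

## 1. Introduction

On a finite graph with edge weights $W_e>0$, the *arboreal gas* is the random acyclic edge set $F$ with law
$$P(F)=Z^{-1}\prod_{e\in F}W_e .$$
Loops count as cycles. When $W\equiv\beta$, this is bond percolation with parameter $\beta/(1+\beta)$ conditioned to have no cycles. We write $T_x$ for the tree containing $x$, and $x\leftrightarrow y$ if $y\in T_x$.

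On $\mathbb Z^d$, let $|\cdot|$ be the supremum norm and $B(x,r)$ the corresponding box. For a box $\Lambda$ and a partition $\phi$ of its inner boundary $\partial\Lambda$, let $P^\phi_\Lambda$ be the arboreal gas with weights $\beta$ on $\Lambda$, with each class of $\phi$ merged to one vertex. A *Gibbs measure* is a law on forests of $\mathbb Z^d$ whose restriction to each box $\Lambda$ is a mixture of the $P^\phi_\Lambda$. Every weak limit of finite-volume measures, with any boundary conditions, is a Gibbs measure.

### Previous results

- There are no infinite trees when $d=2$ (Bauerschmidt, Crawford, Helmuth and Swan [BCHS]).
- For $d\ge3$ and large $\beta$, Bauerschmidt, Crawford and Helmuth [BCH] proved percolation by a renormalisation group analysis on tori. In that regime they also obtained $|x|^{2-d}$ asymptotics for a truncated two-point function.
- For translation-invariant Gibbs measures, Halberstam and Hutchcroft [HH] proved that infinite trees are one-ended, and that there is at most one when $d\le4$.
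- The complete graph [ŁP] and wired regular trees [E, RX] have been analysed exactly.

By analogy with Pemantle's theorem on the uniform spanning forest [Pe], both [BCH] and [HH] conjecture that the supercritical model has infinitely many infinite trees when $d\ge5$. To my knowledge this was not known for any finite $\beta$.

Existence and uniqueness of the infinite-volume limit are also posed as open in [BCH]. A conditional uniqueness theorem for $d=2$ appears in [CR]. The usual monotonicity arguments are unavailable because negative edge correlation is unproved; see [LL] for recent progress.

### New results

**Theorem 1.** For every $d\ge1$ and $\beta>0$ there is exactly one translation-invariant Gibbs measure $\mathbb P_\beta$. It is ergodic, and the arboreal gas on $(\mathbb Z/n\mathbb Z)^d$ converges to it as $n\to\infty$.

Put $\theta=\mathbb P_\beta(|T_0|=\infty)$ and $\tau(x,y)=\mathbb P_\beta(x\leftrightarrow y,\ |T_x|<\infty)$.

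**Theorem 2.** Let $d\ge3$, and let $\beta$ be any value for which $\theta>0$.

(a) If $d\ge5$, there are almost surely infinitely many infinite trees, and
$$\mathbb P_\beta(x\leftrightarrow y)\asymp|x-y|^{4-d}\qquad(x\ne y).$$

(b) For every $d\ge3$, we have $\tau(x,y)\asymp|x-y|^{2-d}$ for $x\ne y$.

The implicit constants depend only on $d$ and $\beta$.

**Theorem 3.** Fix a vertex $\delta$ of a finite connected weighted graph. Let $\mathcal R(x)$ be the effective resistance between $x$ and $\delta$ for the conductances $W$. Then
$$P(x\not\leftrightarrow\delta)\ge P(x\leftrightarrow\delta)^2\,\mathcal R(x).$$
If $\max_y\mathcal R(y)\le1/400$, then also $P(x\not\leftrightarrow\delta)\le2\mathcal R(x)$ for every $x$.

**Corollary 4.** Suppose that every vertex of an infinite, connected, locally finite graph has resistance at most $\rho<\infty$ to infinity, for unit conductances. This holds for every transient transitive graph. If $\beta\ge400\rho$, then every subsequential limit of wired arboreal gases satisfies $P(|T_x|=\infty)\ge1-2\rho/\beta$ for all $x$. On $\mathbb Z^d$ with $d\ge3$, the same bound holds for $\theta$.

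We do not prove that $\theta$ is monotone in $\beta$, and we do not exclude Gibbs measures that are not translation invariant.

### Method

Lyons, Peres and Sun [LPSu] showed that a uniform spanning forest can be *resampled*. Given the vertex sets of its trees, all completions have the same weight, so the forest is a uniform spanning forest of a random graph. They also bounded connection events by random-walk diagrams, using Wilson's algorithm. An analogous resampling property for the arboreal gas was proved in [HH]. The obstacle for $d\ge5$ is the lack of control of random walk on the resulting random graph.

We also use resampling and random-walk diagrams, but condition on less: only on the paths that join boundary points of a box. What remains is a wired arboreal gas. Its branches are reweighted branches of a uniform spanning tree in random conductances $\beta\psi_x\psi_y$. The main observation is that this environment has a log-concave law in suitable coordinates. As a result, $\theta>0$ alone implies that $\psi$ has all positive and negative moments, which is enough to evaluate the diagrams.

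### Results used without proof

We use the matrix-tree theorem, Wilson's algorithm and basic electrical network theory [LP], as well as the Sobolev and Poincaré inequalities on $\mathbb Z^d$. We also use the following.

**(E1)** Marginals of log-concave functions are log-concave [Pr].

**(E2)** For a graph with $m$ edges, the polynomial $\sum_F\beta^{|F|}y^{m-|F|}\prod_{e\in F}z_e$, summed over forests, is strongly log-concave [ALOV, BH]. Polarisation preserves this property for homogeneous polynomials [BH]. If a random $m$-element set has a strongly log-concave generating polynomial, and $\Phi$ changes by at most $\ell$ when one element is exchanged, then by [CGM]
$$P(|\Phi-E\Phi|\ge a)\le2e^{-a^2/(2m\ell^2)}.$$

**(E3)** Under a translation-invariant Gibbs measure, every infinite tree is almost surely one-ended [HH, Theorem 1.4].

**(E4)** Give $\mathbb Z^d$ positive conductances $c_e$. If $u>0$ is harmonic on a graph-metric ball, then $\max u\le C\min u$ on the concentric ball of half the radius. Here $C$ depends only on $d$ and on an upper bound for the average of $c_e^{2d}+c_e^{-2d}$ over the edges touching the ball [ADS, Theorem 1.3].

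**(E5)** Let $\mathsf X,\mathsf Y$ be independent transient Markov chains on a countable set, with the same transition probabilities and arbitrary starting points. Writing $\mathrm{LE}$ for loop-erasure, we have $P(\mathsf Y\text{ hits }\mathrm{LE}(\mathsf X))\ge2^{-8}P(\mathsf Y\text{ hits the trace of }\mathsf X)$ [LPSc].

(E4) and (E5) are needed only for the lower bounds on two-point functions.

## 2. A log-concave environment

Consider a finite connected weighted graph on $V\cup\{\delta\}$. Parallel edges are allowed and loops are discarded. Let $W_{ij}$ be the total weight between $i$ and $j$, and put
$$\eta_i=W_{i\delta},\qquad W_i=\eta_i+\sum_{j\in V}W_{ij},\qquad |W|=\sum_eW_e .$$

For $v\in\mathbb R^V$ let $H=\operatorname{diag}(v)-(W_{ij})_{i,j\in V}$. Let $\Omega$ be the convex set of $v$ for which $H$ is positive definite. On $\Omega$ define
$$G=H^{-1},\qquad \psi=G\eta,\qquad \psi_\delta=1.$$
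By Perron–Frobenius, the Neumann series converges on $\Omega$:
$$G_{xy}=\sum_{k\ge0}\ \sum_{x=i_0,\dots,i_k=y}\frac{W_{i_0i_1}\cdots W_{i_{k-1}i_k}}{v_{i_0}\cdots v_{i_k}}.\tag{1}$$
In particular $G\ge0$ entrywise and $\psi>0$. Define
$$\nu(dv)=(2\pi)^{-|V|/2}\,\mathbf 1_\Omega\,\exp\Big(|W|-\tfrac12\sum_iv_i-\tfrac12\langle\eta,G\eta\rangle\Big)(\det H)^{-1/2}\,dv .$$
This is the random potential of [STZ, SZ, LW].

For $U\subset V$, let $H_U$ be the principal submatrix on $U$. Let $Z_U$ be the forest partition function of the graph in which $V\setminus U$ is merged into $\delta$. The next lemma is essentially known. Its second assertion is a form of the representations in [CJSSS, BCHS].

**Lemma 5.** The measure $\nu$ is a probability measure, and $\nu[\det H_U]=Z_U$ for every $U\subset V$.

*Proof.* Fix $x\in V$. Let $U=V\setminus\{x\}$ and $b=(W_{ix})_{i\in U}$, and put
$$\gamma=v_x-\langle b,H_U^{-1}b\rangle,\qquad w=\eta_x+\langle b,H_U^{-1}\eta_U\rangle .$$
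The matrix $H$ is positive definite exactly when $H_U$ is positive definite and $\gamma>0$. Schur's formulas give
$$\det H=\gamma\det H_U,\quad G_{xx}=\frac1\gamma,\quad\psi_x=\frac w\gamma,\quad\langle\eta,G\eta\rangle=\langle\eta_U,H_U^{-1}\eta_U\rangle+\frac{w^2}\gamma.\tag{2}$$
We have $\int_0^\infty(2\pi\gamma)^{-1/2}e^{-\gamma/2-w^2/(2\gamma)}d\gamma=e^{-w}$. So integrating out $v_x$ replaces $\eta_U$ by $\eta_U+b$ and $|W|$ by $|W|-\eta_x$. The result is the measure $\nu$ of the graph with $x$ merged into $\delta$. By induction $\nu$ has mass one, and it remains only to prove $\nu[\det H]=Z$.

For $a_i>0$ and $a_\delta=1$, let $W^a_{ij}=a_ia_jW_{ij}$. Substituting $v_i\mapsto a_i^2v_i$ in the normalisation for $W^a$ gives
$$\nu\Big[e^{\frac12\sum_i(1-a_i^2)v_i}\Big]=e^{|W|-|W^a|}\prod_ia_i^{-1}.\tag{3}$$
Take $a_i=\sqrt{1-2s_i}$. Modulo the squares $s_i^2$, the logarithm of the right side is
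$$\sum_i(1+W_i)s_i-\sum_{e=ij\subset V}W_es_is_j .$$
Since $\det H$ is affine in each $v_i$, it follows that
$$\nu[\det H]=\sum_M\ \prod_{e\in M}(-W_e)\ \det(I+\mathcal L)_{V\setminus V(M)} .$$
Here $M$ ranges over matchings inside $V$, and $\mathcal L$ is the weighted Laplacian.

By the matrix-tree theorem, the last determinant is the total weight of forests with one root in each tree, in which all vertices of $V(M)\cup\{\delta\}$ are roots. Add $M$ to such a forest. We obtain, bijectively, a forest in which each tree $T\not\ni\delta$ carries either one marked vertex, with sign $+$, or one marked edge, with sign $-$. Each such tree contributes $|V(T)|-|E(T)|=1$. The sum is therefore $Z$. ∎

Our environment is the probability measure
$$\mu=Z^{-1}\det H\cdot\nu,$$
together with the conductances $c_e=W_e\psi_i\psi_j$ for $e=ij$.

Since $H\psi=\eta$, the Laplacian of $c$ restricted to $V$ is $\operatorname{diag}(\psi)H\operatorname{diag}(\psi)$. Its inverse, the Green function killed at $\delta$, is
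$$g(x,y)=\frac{G_{xy}}{\psi_x\psi_y}.\tag{4}$$
Write $\mathrm{UST}_c(\Gamma)$ for the probability that the $c$-weighted spanning tree contains $\Gamma$.

**Lemma 6.**

(a) For every subtree $\Gamma$ containing $\delta$,
$$P(\Gamma\subset F)=\mu\Big[\mathrm{UST}_c(\Gamma)\prod_{i\in V(\Gamma)\setminus\{\delta\}}\psi_i^{\,2-\deg_\Gamma i}\Big].$$

(b) For $x,y\in V$,
$$\mu[G_{xy}]=P(x\leftrightarrow y,\ x\not\leftrightarrow\delta),\quad\mu[\psi_x]=P(x\leftrightarrow\delta),\quad\mu[\psi_x\psi_y]=P(x\leftrightarrow\delta,\ y\leftrightarrow\delta).$$

(c) For $x\in V$ and $p\ge0$, with $C$ an absolute constant,
$$\mu[\psi_x^{3+p}]=\mu[\psi_x^{-p}],\quad\mu[G_{xx}]\le\mu[g(x,x)],\quad\mu[G_{xx}^{5/4}]\le C,\quad\mu[e^{3v_x/8}]\le8e^{W_x/2}.$$

*Proof.* (a) Let $U=V\setminus V(\Gamma)$ and $W^\Gamma=\prod_{e\in\Gamma}W_e$. By Lemma 5,
$$P(\Gamma\subset F)=W^\Gamma Z_U/Z=\mu[W^\Gamma\det H_U/\det H].$$
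The claim follows because the matrix-tree theorem gives
$$\mathrm{UST}_c(\Gamma)=W^\Gamma\,\frac{\det H_U}{\det H}\prod_{i\in V(\Gamma)\setminus\{\delta\}}\psi_i^{\deg_\Gamma i-2}.$$

(b) Cofactor expansion gives $G_{xy}=\sum_\sigma W^\sigma\det H_{V\setminus\sigma}/\det H$, summed over simple paths $\sigma$ from $x$ to $y$ in $V$. The term $\sigma$ has mean $W^\sigma Z_{V\setminus\sigma}/Z=P(\sigma\subset F,\ x\not\leftrightarrow\delta)$. This proves the first identity.

Next add edges $x\delta$ and $y\delta$ with weights $s,t\ge0$. By Lemma 5, the new partition function satisfies
$$\frac{Z(s,t)}Z=\mu\Big[\exp\Big(s(1-\psi_x)+t(1-\psi_y)-\tfrac{s^2}2G_{xx}-stG_{xy}-\tfrac{t^2}2G_{yy}\Big)\Big].$$
We may take right derivatives at $0$ under the integral. Indeed, $HG=I$ gives $W_{ij}G_{jk}\le v_iG_{ik}$. By connectivity, every entry of $G$ is then at most a polynomial in $v$ times $\langle\eta,G\eta\rangle$. So all entries have all moments under $\mu$.

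Applying $\partial_s$ gives $P(x\not\leftrightarrow\delta)=\mu[1-\psi_x]$. Applying $\partial_s\partial_t$ gives
$$P(x,y,\delta\text{ lie in three different trees})=\mu[(1-\psi_x)(1-\psi_y)-G_{xy}].$$
Adding the first identity yields $\mu[(1-\psi_x)(1-\psi_y)]=P(x\not\leftrightarrow\delta,\ y\not\leftrightarrow\delta)$. This proves (b).

(c) Condition on $(v_i)_{i\ne x}$. By (2), $\gamma$ has density proportional to $\gamma^{1/2}e^{-\gamma/2}e^{-w^2/(2\gamma)}$. The last factor is increasing, so $\gamma$ stochastically dominates a $\chi^2_3$ variable. This gives the third claim.

The variable $t=\log\psi_x$ has conditional density proportional to $e^{-3t/2-w\cosh t}$. The substitution $t\mapsto-t$ gives the first claim. The conditional mean of $e^t$ is at most that of $e^{-t}$. Since $G_{xx}=e^t/w$ and $g(x,x)=e^{-t}/w$, the second claim follows.

Finally, the substitution used for (3) gives
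$$\mu\Big[e^{\frac12\sum_i(1-a_i^2)v_i}\Big]=e^{|W|-|W^a|}\,\frac{Z(W^a)}{Z(W)}\prod_ia_i^{-3}.$$
Take $a_x=1/2$ and all other $a_i=1$, and use $Z(W^a)\le Z(W)$. ∎

The next lemma turns a weak concentration estimate into a power-law bound on the whole lower tail.

**Lemma 7.** Let $X$ be a convex combination of the $\psi_x$, $x\in V$. Let $0<a<b$, $p>0$ and $\varepsilon\in(0,1)$ satisfy
$$\mu(a<X<b)\ge1-\varepsilon,\qquad(b/a)^p\le(1-\varepsilon)/\varepsilon .$$
Then $\mu(X\le s)\le\varepsilon(s/a)^p$ for $0<s\le a$.

*Proof.* Each term of (1) is log-convex in $v$, and sums of log-convex functions are log-convex. Hence $\log X$ and $\langle\eta,G\eta\rangle$ are convex on $\Omega$.

The density of $\mu$ contains $\det H$ to the power $+1/2$, and $\log\det H$ is concave. So this density is log-concave.

The set $\{(v,t):v\in\Omega,\ \log X(v)\le t\}$ is convex. By (E1), the function $h(t)=\log\mu(X\le e^t)$ is concave. We have $h(\log a)\le\log\varepsilon$, and we may assume $h(\log a)>-\infty$. The chord of $h$ over $[\log a,\log b]$ has slope at least $p$. Therefore $h(t)\le\log\varepsilon-p(\log a-t)$ for $t\le\log a$. ∎

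## 3. Proof of Theorem 3

**Lower bound.** Let $f$ be the voltage for the conductances $W$ with $f(x)=1$ and $f(\delta)=0$. Dirichlet's principle gives $1/g(x,x)\le\sum_ec_e(\nabla_ef)^2$. Since $\mu[\psi_i\psi_j]\le1$, we get $\mu[1/g(x,x)]\le1/\mathcal R(x)$. By (4) and Cauchy–Schwarz,
$$\mu[\psi_x]^2\le\mu[G_{xx}]\,\mu[1/g(x,x)].$$
Lemma 6(b) now gives the lower bound.

**Upper bound.** Let
$$q=\max_yP(y\not\leftrightarrow\delta)=\max_y\mu[(1-\psi_y)^2].$$
Suppose first that $q\le1/200$. Then $\mu(|\psi_y-1|\ge1/5)\le1/8$ for every $y\in V$. Lemma 7 with $a=4/5$, $b=6/5$, $\varepsilon=1/8$ and $p=4$ gives
$$\mu[\psi_y^{-2}]\le\frac{25}{16}\Big(1+\frac18\int_1^\infty s^{-2}ds\Big)=\frac{225}{128}.$$
Let $(j_e)$ be the unit current from $x$ to $\delta$ for the conductances $W$. Lemma 6, Thomson's principle and Cauchy–Schwarz give
$$P(x\not\leftrightarrow\delta)=\mu[G_{xx}]\le\mu[g(x,x)]\le\sum_ej_e^2\,\mu[c_e^{-1}]\le\frac{225}{128}\,\mathcal R(x).\tag{5}$$
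So if $\max\mathcal R\le1/400$, then $q\le1/200$ implies $q<1/200$.

Now multiply all weights by $t\ge1$. This preserves the hypothesis on $\mathcal R$. The resulting function $q(t)$ is continuous, tends to $0$ as $t\to\infty$, and never equals $1/200$. Hence $q(1)<1/200$, and (5) applies. ∎

## 4. Uniqueness and resampling

Let $P^0$ be the arboreal gas on a box $\Lambda$ with no vertices merged. For a local function $f$, let $f_x$ be its translate by $x$. Let $J$ be the set of $x\in\Lambda$ for which $f_x$ depends only on edges of $\Lambda$.

We deduce uniqueness from concentration, a principle used for spin systems in [CMRU].

**Lemma 8.** Let $f$ be local with values in $[0,1]$. Let $P'$ be a probability measure with $P'\le e^KP^0$, where $K\ge1$. Then
$$\sum_{x\in J}\big|P'[f_x]-P^0[f_x]\big|\le C_f\sqrt{K|\Lambda|}.$$

*Proof.* Let $m$ be the number of edges of $\Lambda$. Sample $F$ from $P^0$, and add a uniformly chosen $(m-|F|)$-subset of $m$ dummy elements. The generating polynomial of the resulting $m$-element set is proportional to the polarisation of the polynomial in (E2).

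Suppose $f$ depends on $k$ edges, and let $\Phi=\sum_{x\in J}s_xf_x$ with signs $s_x=\pm1$. One exchange alters $\Phi$ by at most $2k$. By (E2),
$$P'\big(|\Phi-P^0[\Phi]|\ge a\big)\le\min\big\{1,\ 2e^{K-a^2/(8mk^2)}\big\}.\tag{6}$$
Choose $s_x$ to be the sign of $P'[f_x]-P^0[f_x]$, and integrate over $a$. ∎

For $D\subset\Lambda$, let $Z^{-D}$ be the total weight of the forests of $\Lambda$ with no edge touching $D$. If $Z^0$ is the partition function of $P^0$, then
$$Z^0\le(1+\beta)^{2d|D|}Z^{-D}.\tag{7}$$

**Proof of Theorem 1.** Every configuration allowed by $P^\phi_\Lambda$ is a forest of $\Lambda$, and every forest avoiding $\partial\Lambda$ is allowed. By (7), $P_\Lambda^\phi\le e^{C|\partial\Lambda|}P^0$. The same bound holds for the restriction to $\Lambda$ of any Gibbs measure.

If $\mathbb P$ and $\mathbb P'$ are translation-invariant Gibbs measures, Lemma 8 gives
$$|J|\,\big|\mathbb P[f]-\mathbb P'[f]\big|\le C\sqrt{|\partial\Lambda||\Lambda|}.$$
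Letting $\Lambda$ grow shows that $\mathbb P=\mathbb P'$.

Every subsequential limit of the torus measures is a translation-invariant Gibbs measure. This gives existence and convergence.

By (6) with all $s_x=1$, the variance of $|J|^{-1}\sum_{x\in J}f_x$ under $\mathbb P_\beta$ tends to zero for every local $f$. This gives ergodicity. ∎

**Proof of Corollary 4.** In a wired finite graph, all resistances to the boundary are at most $\rho/\beta$. By Theorem 3, a vertex at distance more than $k$ from the boundary is connected to distance $k$ with probability at least $1-2\rho/\beta$.

This event is local, so the bound passes to weak limits. On $\mathbb Z^d$ it also passes to $\mathbb P_\beta$, by Lemma 8 applied to the wired measure and to $\mathbb P_\beta$. Now let $k\to\infty$. ∎

We turn to the resampling property. The *backbone* $S$ of a forest $F$ in $\Lambda$ is the union of all simple paths of $F$ that join two distinct vertices of $\partial\Lambda$. Put $D=\partial\Lambda\cup V(S)$.

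**Lemma 9.** Under any mixture of the measures $P_\Lambda^\phi$, the conditional law of $F$ given $S$ is $P^0(\cdot\mid S)$, and this is at most $e^{C|D|}P^0$. Under this law, $F\setminus S$ is the arboreal gas on $\Lambda$ with $D$ merged to one vertex.

*Proof.* Any cycle created by merging the classes of $\phi$ consists of boundary-to-boundary paths. So whether a forest is allowed by $\phi$ depends only on its backbone. This identifies the conditional law.

We claim that the forests with backbone $S$ are exactly the disjoint unions $S\cup F'$, where $F'$ is a forest each of whose trees contains at most one vertex of $D$. Attaching such trees to $S$ creates no cycle and no new boundary-to-boundary path.

Conversely, suppose that $F\setminus S$ contains a path between distinct vertices of $D$. We may take its interior to lie outside $D$. If its ends lie in one component of the graph $(D,S)$, then $F$ has a cycle. Otherwise it extends through $S$ to a simple boundary-to-boundary path, so it belongs to the backbone. Both cases are impossible. This proves the claim and the last assertion.

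Finally, the claim and (7) give $P^0(S)\ge\beta^{|S|}(1+\beta)^{-2d|D|}$. Since $|S|\le|D|$, this is at least $e^{-C|D|}$. ∎

## 5. The environment in infinite volume

From now on $d\ge3$ and $\theta>0$, and $A$ has law $\mathbb P_\beta$. Constants may depend on $d$ and $\beta$, but not on any vertex.

Let $\xi_n$ be uniform on $B(0,n)$ and independent of $A$. Let $\Lambda_n=B(\xi_n,n)$, and let $S_n$ be the backbone of $A$ in $\Lambda_n$. Put
$$U_n=\Lambda_n\setminus\big(\partial\Lambda_n\cup V(S_n)\big),\qquad\mathcal F_n=\sigma(\xi_n,S_n).$$
Merge $\mathbb Z^d\setminus U_n$ into a vertex $\delta_n$. By Lemma 9, given $\mathcal F_n$, the edges of $A$ touching $U_n$ form the arboreal gas on $U_n\cup\{\delta_n\}$.

Given $\mathcal F_n$, sample $v$ from the measure $\mu$ of this graph. Let $\psi^n$ be the resulting field, with $\psi^n=1$ off $U_n$.

**Lemma 10.**

(a) For each $x$, we have $\mathbb P(x\in U_n)\to1$, and $\mathbf 1\{x\leftrightarrow\delta_n\}\to\mathbf 1\{|T_x|=\infty\}$ in probability.

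(b) For bounded measurable $f$, we have $\mathbb E[f(A)\mid\mathcal F_n]\to\mathbb Ef(A)$ in $L^1$.

*Proof.* (a) The distance from $x$ to the complement of $\Lambda_n$ tends to infinity in probability. A backbone vertex in the interior has two edge-disjoint paths to $\partial\Lambda_n$. By (E3), almost surely $x$ does not have two edge-disjoint paths to arbitrarily large distance. This proves the first claim.

For the second, an infinite tree must leave $U_n$. A finite tree contained in $\Lambda_n\setminus\partial\Lambda_n$ lies in $U_n$.

(b) By $L^1$ approximation, we may take $f$ local with values in $[0,1]$. Let $\Lambda=B(0,n)$, with $S$ and $D$ as in Lemma 9. By translation invariance, the $L^1$ distance in question equals
$$|\Lambda|^{-1}\sum_{x\in\Lambda}\mathbb E\big|\mathbb E[f_x\mid S]-\mathbb Ef_x\big|.$$
Apply Lemma 8 to the conditional law and to the unconditional law. The expression is at most $o(1)+C\,\mathbb E\sqrt{|D|/|\Lambda|}$. This tends to zero, because $\mathbb E|D|/|\Lambda|=\mathbb P(0\notin U_n)\to0$. ∎

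**Lemma 11.** For each $p\ge1$ there is $C_p<\infty$ such that, for every $x$,
$$\mathbb P\Big(\mathbb E\big[(\psi^n_x)^p+(\psi_x^n)^{-p}\,\big|\,\mathcal F_n\big]\le C_p\Big)\longrightarrow1 .$$

*Proof.* Let $\varepsilon=3^{-2p-1}/2$. By ergodicity, we can fix $R$ so that the fraction of vertices of $B(x,R)$ in infinite trees has variance less than $\varepsilon\theta^2/4$. This $R$ does not depend on $x$.

Let $X$ be the average of $\psi^n$ over $B(x,R)$. Let $Y$ be the fraction of vertices of $B(x,R)$ connected to $\delta_n$. By Lemma 6(b),
$$\mathbb E[(X-\theta)^2\mid\mathcal F_n]=\mathbb E[(Y-\theta)^2\mid\mathcal F_n].$$
By Lemma 10, with probability tending to one, this quantity is at most $\varepsilon\theta^2/4$ and $B(x,R)\subset U_n$. We work on that $\mathcal F_n$-measurable event.

Chebyshev's inequality gives $\mu(\theta/2<X<3\theta/2)\ge1-\varepsilon$. By Lemma 7, $\mu(X\le s)\le(2s/\theta)^{2p+1}$ for all $s>0$. Hence $\mu[X^{-2p}]$ is bounded by a constant.

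The equation $H\psi=\eta$ gives $\psi^n_j\le v_i\psi^n_i/\beta$ for neighbours $i,j\in U_n$. Therefore
$$(\psi^n_x)^{-1}\le X^{-1}\prod_{i\in B(x,R)}(1+v_i/\beta).$$
By the exponential moment in Lemma 6(c), the product has bounded moments of every order. Cauchy–Schwarz now bounds $\mu[(\psi^n_x)^{-p}]$. Finally, Lemma 6(c) gives $\mu[(\psi^n_x)^p]\le1+\mu[(\psi^n_x)^{-p}]$. ∎

For $x,y,z\in U_n$, define the following quantities from the conductances $\beta\psi^n_i\psi^n_j$.

- $u^n_z(x)=g(x,z)/g(z,z)$ is the probability that the walk from $x$ hits $z$ before $\delta_n$.
- $\kappa_z^n=1/g(z,z)$ is the effective conductance from $z$ to $\delta_n$.
- $\pi^n_z(x,y)$ is the probability that the spanning tree paths from $x$ and $y$ to $\delta_n$ first meet at $z$.

If an argument lies outside $U_n$, set $u^n=\pi^n=0$ and $\kappa^n=1$.

By Lemma 11, each sequence $\log\psi_x^n$ is tight. So is each sequence $\log\kappa^n_z$. Indeed, $\kappa_z^n\le\beta\psi^n_z\sum_{y\sim z}\psi^n_y$ for $z\in U_n$, and $\mathbb E[(\psi^n_z)^2/\kappa^n_z]\le1$ by (4) and Lemma 6(b).

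We pass to a subsequence along which all these variables converge jointly in law to a limit $(\psi,u,\kappa,\pi)$. Put
$$c_{xy}=\beta\psi_x\psi_y,\qquad\mathcal Lf(x)=\sum_{y\sim x}c_{xy}\big(f(x)-f(y)\big),\qquad\mathcal E(f,h)=\sum_ec_e\nabla_ef\,\nabla_eh,$$
and $\mathcal E(f)=\mathcal E(f,f)$.

**Proposition 12.** The limit has the following properties.

(a) $\sup_x\mathbb E[\psi_x^p+\psi_x^{-p}]<\infty$ for every $p$.

(b) Almost surely $0<u_z\le1$, $u_z(z)=1$ and $\mathcal Lu_z=\kappa_z\mathbf 1_{\{z\}}$, with $0<\kappa_z\le\sum_{y\sim z}c_{zy}$. Moreover, $\mathcal E(u_z\wedge\lambda)\le\lambda\kappa_z$ for all $\lambda>0$.

(c) $\tau(x,z)=\mathbb E[\psi_x\psi_zu_z(x)/\kappa_z]$.

(d) For $x\ne y$, we have $\pi_z(x,y)\le u_z(x)u_z(y)$, and
$$\mathbb P_\beta(x\leftrightarrow y,\ |T_x|=\infty)=\sum_z\mathbb E\Big[\frac{\psi_x\psi_y}{\psi_z}\,\pi_z(x,y)\Big].$$

*Proof.* Part (a) follows from Lemma 11 and Fatou's lemma.

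(b) The local relations hold in finite volume and pass to the limit. Positivity of $u_z$ follows from the minimum principle. In finite volume,
$$\mathcal E(u_z\wedge\lambda)\le\mathcal E(u_z,u_z\wedge\lambda)=\kappa_z(1\wedge\lambda).$$
The energy bound passes to the limit by lower semicontinuity.

(c) By (4), the finite-volume integrand is $G_{xz}$, taken to be $0$ if $x$ or $z$ is outside $U_n$. Its mean is $\mathbb P(x\leftrightarrow z,\ x\not\leftrightarrow\delta_n)$, which tends to $\tau(x,z)$ by Lemma 10(a). It is uniformly integrable, by Lemma 6(c) and the inequality $G_{xz}\le(G_{xx}+G_{zz})/2$.

(d) Run Wilson's algorithm rooted at $\delta_n$, first from $x$ and then from $y$. The two paths can first meet at $z$ only if both independent walks hit $z$. This proves the inequality.

Let $E^n_z$ be the event that $x,y,z\in U_n$, that $A$ connects both $x$ and $y$ to $\delta_n$, and that these two paths first meet at $z$. For the union $\Gamma$ of two such paths, the product in Lemma 6(a) is $\psi^n_x\psi^n_y/\psi^n_z$. This remains true when $z\in\{x,y\}$. Summing over $\Gamma$ gives
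$$\mathbb P(E_z^n\mid\mathcal F_n)=\mathbb E\Big[\frac{\psi^n_x\psi^n_y}{\psi^n_z}\,\pi^n_z(x,y)\ \Big|\ \mathcal F_n\Big].$$
By Lemma 11, the integrand has bounded conditional second moment on an $\mathcal F_n$-event of probability tending to one. Restricting to that event and taking limits gives
$$\mathbb P(E^n_z)\to\mathbb E[\psi_x\psi_y\psi_z^{-1}\pi_z(x,y)].$$

On the other hand, suppose $T_x$ is infinite and fix $k$. By (E3) and Lemma 10(a), with probability tending to one, the path from $x$ to $\delta_n$ begins with the first $k$ steps of the unique ray from $x$. The same holds for $y$. Hence $\mathbb P(E^n_z)$ tends to the probability that $x$ and $y$ lie in one infinite tree and their rays first meet at $z$. Now sum over $z$. ∎

## 6. Hitting probabilities

Let $\mathcal M(x,r)=r^{-d}\sum_e(c_e^{2d}+c_e^{-2d})$, summed over the edges touching $B(x,r)$. Then $\mathcal M\ge1$. By Proposition 12(a), every moment of $\mathcal M(x,r)$ is bounded uniformly in $x$ and $r\ge1$.

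We need a mean value inequality with polynomial dependence on $\mathcal M$. The proof is Moser's iteration, as in [ADS].

**Lemma 13.** There are $C,b$ depending only on $d$ with the following property. If $r\ge1$ is an integer and $u\ge0$ is harmonic on $B(x,r)$, then
$$u(x)\le C\,\mathcal M(x,r)^b\Big(r^{-d}\sum_{B(x,r)}u^{1/4}\Big)^4 .$$

*Proof.* Write $\|f\|_{a,\rho}=(r^{-d}\sum_{B(x,\rho)}|f|^a)^{1/a}$, $m(\rho)=\max_{B(x,\rho)}u$ and $N=\|u\|_{1/4,r}$. Define $s$, $t$ and $\chi>1$ by
$$\frac1s=\frac12+\frac1{4d},\qquad\frac1t=\frac12-\frac1{4d},\qquad\frac1{\chi t}=\frac1s-\frac1d .$$

Take integers $0\le\rho<\rho'\le r$, and put $\Delta=\rho'-\rho$. Let $\varphi$ be a cutoff equal to $1$ on $B(x,\rho)$ and to $0$ off $B(x,\rho'-1)$, with $|\nabla\varphi|\le1/\Delta$. If $f\ge0$ is subharmonic on $B(x,r)$, then
$$\mathcal E(\varphi f)=\mathcal E(f,\varphi^2f)+\sum_{ij}c_{ij}f_if_j(\varphi_i-\varphi_j)^2\le\sum_{ij}c_{ij}f_if_j(\varphi_i-\varphi_j)^2 .$$
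Apply the Sobolev inequality $\|h\|_{\ell^{\chi t}}\le C\|\nabla h\|_{\ell^s}$ to $h=\varphi f$. Use Hölder's inequality once to insert the conductances and once to remove them. This gives
$$\|f\|_{\chi t,\rho}\le C\mathcal M\,\frac r\Delta\,\|f\|_{t,\rho'} .$$

Iterate this inequality inward from radius $\rho'$. At step $k=1,\dots,K=\lfloor\log_2\Delta\rfloor$, use $f=u^{\chi^{k-1}}$ and reduce the radius by $\lfloor2^{-k}\Delta\rfloor$. Then use
$$m(\rho)\le r^{d/(t\chi^K)}\|u\|_{t\chi^K,\rho},\qquad r^{d/(t\chi^K)}\le C(r/\Delta)^d .$$
Since $\sum_kk\chi^{-k}<\infty$, we obtain, for some $b_1=b_1(d)$,
$$m(\rho)\le C(\mathcal Mr/\Delta)^{b_1}\|u\|_{t,\rho'}\le C(\mathcal Mr/\Delta)^{b_1}\,m(\rho')^{1-1/(4t)}N^{1/(4t)} .$$
With $b=4tb_1$, Young's inequality gives
$$m(\rho)\le2^{-b-4d}\,m(\rho')+C(\mathcal Mr/\Delta)^bN .$$
Iterate this outward from $\rho=0$, with increments $\lfloor2^{-k}r\rfloor$ for $1\le k\le\log_2r$. Bound the last term using $m(r)\le r^{4d}N$. The result is $m(0)\le C\mathcal M^bN$. ∎

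**Lemma 14.** For every $q\ge1$,
$$\mathbb E[u_z(x)^q]^{1/q}\le C_q(1+|x-z|)^{2-d}.$$
Almost surely $u_z(x)\to0$ as $|x|\to\infty$, the walk with conductances $c$ is transient, and $u_z(x)$ is its probability of hitting $z$ from $x$.

*Proof.* We have $\tau(y,z)\le\mathbb P_\beta(|y-z|\le|T_z|<\infty)\to0$ as $|y|\to\infty$. By Proposition 12(a) and (c), $u_z(y)\to0$ in probability, and hence in mean.

We may assume $r=|x-z|\ge2$. Let $Q_j=B(z,2^{j+1}r)$, and write $(f)_j$ for the average of $f$ over $Q_j$. By Fatou's lemma, $\liminf_j(u_z)_j=0$ almost surely.

Let $m_j$ be the average of $1/c_e$ over the edges of $Q_{j+1}$. The $\ell^1$ Poincaré inequality and Cauchy–Schwarz give, for any $f$,
$$|(f)_j-(f)_{j+1}|\le C(2^jr)^{1-d}\sum_{e\subset Q_{j+1}}|\nabla_ef|\le C(2^jr)^{1-d/2}\,m_j^{1/2}\,\mathcal E(f)^{1/2}.$$
Take $f=(u_z\wedge\lambda)/\lambda$, which has energy at most $\kappa_z/\lambda$, and sum over $j\ge0$. For all $\lambda>0$ we obtain
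$$\frac{|\{y\in Q_0:u_z(y)\ge\lambda\}|}{|Q_0|}\le\sqrt{K/\lambda},\qquad K:=C\kappa_zr^{2-d}\Big(\sum_{j\ge0}2^{j(1-d/2)}m_j^{1/2}\Big)^2 .$$
Consequently
$$(u_z^{1/4})_0\le\int_0^\infty\min\{1,K^{1/2}s^{-2}\}\,ds=2K^{1/4}.$$

The function $u_z$ is harmonic on $B(x,r-1)\subset Q_0$. By Lemma 13, $u_z(x)\le C\mathcal M(x,r-1)^bK$. Since $d\ge3$, Proposition 12 shows that every moment of $r^{d-2}K$ is bounded. Hölder's inequality now gives the moment bound.

Taking $q>d/(d-2)$ shows that $\sum_xu_z(x)^q<\infty$ almost surely. So $u_z$ vanishes at infinity. Optional stopping identifies it with the hitting probability of $z$, and transience follows. ∎

**Lemma 15.** There are $c_0>0$ and $L_0$ such that, for all $z$ and all integers $L\ge L_0$,
$$\mathbb P\big(u_z(y)\ge c_0L^{2-d}\text{ for all }y\text{ with }L\le|y-z|\le4L\big)\ge3/4 .$$

*Proof.* Proposition 12(c) gives $\mathbb E[\psi_z^2/\kappa_z]\le1$. Together with the moment bounds, this yields a constant $C_1$ such that, with probability at least $3/4$, both $\kappa_z\ge1/C_1$ and $\mathcal M(z,5L)\le C_1$. We work on this event.

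Let $\lambda$ be the maximum of $u_z$ on the annulus $L\le|y-z|\le4L$. Let $\varphi$ equal $1$ on $B(z,L)$ and $0$ off $B(z,2L-1)$, with $|\nabla\varphi|\le1/L$. Its gradient is supported in the annulus, so
$$\kappa_z=\mathcal E(u_z,\varphi)=\mathcal E(u_z\wedge\lambda,\varphi)\le(\lambda\kappa_z)^{1/2}(CL^{d-2})^{1/2}.$$
Thus $\lambda\ge L^{2-d}/C$.

Now apply (E4) along a chain of boundedly many balls of radius $\lfloor L/2\rfloor$ centred in the annulus. This gives $u_z\ge\lambda/C$ throughout the annulus. ∎

## 7. Proof of Theorem 2

Let $L=|x-y|\ge1$. By Proposition 12(b) and (c), $\mathbb P_\beta(x\leftrightarrow y)\ge\tau(x,y)>0$. By translation invariance, it therefore suffices to prove the lower bounds for $L\ge L_0$.

**Finite trees.** Proposition 12(c) gives $\tau(x,y)=\mathbb E[\psi_x\psi_yu_y(x)/\kappa_y]$. By Lemma 6(c) and Fatou's lemma, $\psi_y^2/\kappa_y$ is bounded in $L^{5/4}$. Hölder's inequality and Lemma 14 give
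$$\tau(x,y)\le\big\|\psi_y^2/\kappa_y\big\|_{5/4}\,\big\|\psi_x/\psi_y\big\|_{10}\,\big\|u_y(x)\big\|_{10}\le CL^{2-d}.$$
For the lower bound, Proposition 12(a) and (b) show that $\psi_x\psi_y/\kappa_y\ge1/C$ with probability at least $3/4$. Combining this with Lemma 15 gives $\tau(x,y)\ge L^{2-d}/C$. This proves part (b).

From now on let $d\ge5$. Write $\omega_z=\psi_x\psi_y/\psi_z$ and $\pi_z=\pi_z(x,y)$.

**Upper bound.** By Proposition 12, Lemma 14 and Hölder's inequality,
$$\sum_z\mathbb E\big[(\omega_z+\omega_z^{-1})\pi_z\big]\le C\sum_z(1+|x-z|)^{2-d}(1+|y-z|)^{2-d}\le CL^{4-d}.\tag{8}$$
Together with Proposition 12(d) and part (b), this gives $\mathbb P_\beta(x\leftrightarrow y)\le CL^{4-d}$.

**Infinitely many trees.** By ergodicity, the number of infinite trees is almost surely constant. Suppose it equals $k<\infty$. Let $N$ be the number of vertices of a box $\Lambda$ that lie in infinite trees. By Cauchy–Schwarz,
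$$N^2\le k\,\#\{(a,b)\in\Lambda^2:a\leftrightarrow b\}.$$
Taking expectations gives
$$\theta^2\le k|\Lambda|^{-2}\sum_{a,b\in\Lambda}\mathbb P_\beta(a\leftrightarrow b).$$
By the upper bound, the right side tends to zero as $\Lambda$ grows. This contradicts $\theta>0$.

**Lower bound.** Given the limiting environment, let $\mathsf X$ and $\mathsf Y$ be independent walks from $x$ and $y$, with joint law $P^c$. We first show that, almost surely,
$$\sum_z\pi_z\ge P^c\big(\mathsf Y\text{ hits }\mathrm{LE}(\mathsf X)\big).\tag{9}$$

By Skorokhod's representation, we may assume that the convergence in Section 5 is almost sure and that each vertex eventually lies in $U_n$. Fix such a realisation, and let $\mathsf X^n,\mathsf Y^n$ be the finite-volume walks killed at $\delta_n$. Up to the exit from any fixed box, they converge in total variation to $\mathsf X,\mathsf Y$.

Fix a finite set $K$. The probability that $\mathsf X^n$ visits $K$ after reaching $\partial B(0,r)$ has limit superior, as $n\to\infty$, at most
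$$\max_{|a|=r}\sum_{w\in K}u_w(a).$$
The same bound holds for $\mathsf X$, and it tends to zero as $r\to\infty$ by Lemma 14.

So we can choose $r<r'$ such that the following holds with probability arbitrarily close to one, for $\mathsf X$ and for $\mathsf X^n$ with $n$ large. The walk avoids $K$ after reaching $\partial B(0,r)$, and it avoids $B(0,r)$ after reaching $\partial B(0,r')$. On this event, the part of its loop-erasure in $K$ is determined by the walk stopped at $\partial B(0,r')$. Hence $\mathrm{LE}(\mathsf X^n)\cap K$ converges in law to $\mathrm{LE}(\mathsf X)\cap K$.

By Wilson's algorithm, it follows that
$$\sum_{z\in K}\pi_z\ge P^c\big(\mathsf Y\text{ hits }\mathrm{LE}(\mathsf X)\text{ before leaving }K\big).$$
Letting $K\uparrow\mathbb Z^d$ proves (9).

Now let $Q=\{z:2L\le|z-x|\le3L\}$, and let $I$ be the number of points of $Q$ visited by both walks. Every $z\in Q$ is at distance between $L$ and $4L$ from both $x$ and $y$. Averaging over the walks and the environment, Lemma 15 gives
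$$\mathbb EI=\sum_{z\in Q}\mathbb E[u_z(x)u_z(y)]\ge L^{4-d}/C .$$
By the strong Markov property, $\mathsf X$ visits both $z$ and $w$ with probability at most $u_z(x)u_w(z)+u_w(x)u_z(w)$. The analogous bound holds for $\mathsf Y$. Lemma 14 and Hölder's inequality give
$$\mathbb EI^2\le CL^{4-2d}\sum_{z,w\in Q}(1+|z-w|)^{4-2d}\le CL^{4-d}.$$
Thus $\mathbb P(I>0)\ge(\mathbb EI)^2/\mathbb EI^2\ge L^{4-d}/C$. By (E5) and (9), $\sum_z\mathbb E\pi_z\ge L^{4-d}/C$.

Finally, Cauchy–Schwarz, Proposition 12(d) and (8) give
$$\Big(\sum_z\mathbb E\pi_z\Big)^2\le\Big(\sum_z\mathbb E[\omega_z\pi_z]\Big)\Big(\sum_z\mathbb E[\omega_z^{-1}\pi_z]\Big)\le CL^{4-d}\,\mathbb P_\beta(x\leftrightarrow y).$$
Therefore $\mathbb P_\beta(x\leftrightarrow y)\ge L^{4-d}/C$. ∎
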